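\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\jb}[1]{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}

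\title[Diffusion approximation with a white noise limit]{Diffusion approximation for fully coupled stochastic reaction-diffusion equations with a space-time white noise limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a slow-fast stochastic reaction-diffusion system on the circle whose fast component decorrelates in space as well as in time. The two components are coupled nonlinearly in both directions. We prove that, after renormalization, the slow component converges to the It\^o solution of a nonlinear stochastic heat equation driven by space-time white noise. The effective noise is given by Green--Kubo formulas, and the two divergent counterterms are unique. This is a counterpart of the Wong--Zakai theorems of Hairer--Pardoux and Chandra--Shen in which the noise is produced by a dynamics that depends on the solution. The proof uses Poisson equations and It\^o calculus, and no regularity structures.
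\end{abstract}

\maketitle

\section{Introduction}

Let $0<\eps\ll1$. A standard model for a concentration $X^\eps$ in a rapidly varying environment $Y^\eps$ is
\begin{equation}\label{old}
\left\{\begin{aligned}
\p_tX^\eps&=\Delta X^\eps+f(X^\eps,Y^\eps)+\eps^{-1/2}b(X^\eps,Y^\eps),\\
\p_tY^\eps&=\eps^{-1}\big[\Delta Y^\eps+g(X^\eps,Y^\eps)\big]+\eps^{-1/2}\dot W^Q,
\end{aligned}\right.
\end{equation}
where $W^Q$ is a $Q$-Wiener process. When $b=0$, the limit of $X^\eps$ is described by the averaging principle \cite{CF,Ce,Br}. When $b$ is centered but not zero, the fast motion leaves behind a new noise and a new drift. In finite dimensions this diffusion approximation goes back to Papanicolaou, Stroock and Varadhan \cite{PSV}; see \cite{PV,RX,XZ} for later developments. Xie and Yang \cite{XY} treated \eqref{old} on an interval, with trace class noises and an optional noise in the slow equation, and obtained weak order $1/2$. A noise-induced drift also appears in the small mass limit of Cerrai and Xi \cite{CX}, where the noise is colored in space.

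In \eqref{old} the diffusion of $Y^\eps$ is accelerated together with its reaction. The environment therefore keeps a correlation length of order one, and the limiting noise is correlated in space. If only the reaction is fast, the correlation length is $\eps^{1/2}$. In this regime one expects space-time white noise to emerge, and it is the regime studied here. On $\T=\R/\mathbb Z$ we consider
\begin{equation}\label{sys}
\left\{\begin{aligned}
\p_tX^\eps&=\Delta X^\eps+f(X^\eps,Y^\eps)+\eps^{-3/4}b(X^\eps,Y^\eps)-C_\eps(X^\eps),& X^\eps(0)&=X_0,\\
\p_tY^\eps&=\nu\Delta Y^\eps+\eps^{-1}g(X^\eps,Y^\eps)+\eps^{-1/4}\dot W,& Y^\eps(0)&=Y_0.
\end{aligned}\right.
\end{equation}
Here $\nu>0$, $X^\eps$ is real valued, $Y^\eps$ is $\R^d$-valued, and $\dot W$ is an $\R^d$-valued space-time white noise. The power $\eps^{-1/4}$ keeps $Y^\eps$ of order one, and $\eps^{-3/4}$ is the central limit scaling in space-time. We construct smooth functions $c_1,c_2,c_3$ such that, with
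\begin{equation}\label{counter}
C_\eps=\eps^{-1/2}c_1+\eps^{-1/4}c_2+c_3,
\end{equation}
$X^\eps$ converges to the It\^o solution of
\begin{equation}\label{limit}
\p_t\bar X=\Delta\bar X+\bar f(\bar X)+\Sigma(\bar X)\cdot\dot W+\Upsilon(\bar X)\dot{\tilde W},\qquad \bar X(0)=X_0,
\end{equation}
where $\dot{\tilde W}$ is a scalar space-time white noise independent of $W$.

The closest earlier results concern a \emph{prescribed} noise which enters \emph{linearly}. Hairer and Pardoux \cite{HP} used regularity structures to treat $\p_tu=\Delta u+H(u)+G(u)\zeta_\eps$, with $\zeta_\eps$ a mollified white noise. Chandra and Shen \cite{CS} allowed stationary non-Gaussian fields with exponentially decaying cumulants, and found the second divergent order in \eqref{counter}. For $G(u)=u$ see also \cite{HL} and the probabilistic proofs in \cite{GT,Ge}. Stochastic analysis has recently been used for a different renormalization problem in \cite{DG}. We know of no result of this kind in which the environment reacts to the solution.

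Feedback changes the problem in two ways. First, the law of the noise is not known in advance. Second, $Y^\eps$ responds to $X^\eps$ over a window of width $\eps^{1/2}$. Formally, eliminating $Y^\eps$ then produces terms such as
\[
\eps^{1/4}k(X^\eps)\Delta X^\eps\qquad\text{and}\qquad \eps^{1/4}\mu(X^\eps)|\p_xX^\eps|^2 .
\]
Since $\p_xX^\eps$ has size $\eps^{-1/4}$, the second term diverges, and it has to be computed beyond its leading order.

Our main tool is an exact decomposition of local observables (Proposition \ref{poisson}). Every reflection invariant local observable is the sum of a function of $X^\eps$, a term in the range of the uncoupled generator, a spatial divergence, and a term that is cubic in the increments of $X^\eps$. Four applications of this decomposition reduce the singular reaction to a martingale plus terms for which a law of large numbers is enough.

The use of correctors follows \cite{PSV,PV,XY}. The form of the decomposition is modelled on Varadhan's nongradient method \cite{Va}, and Lemma \ref{lln} is a replacement lemma in the sense of hydrodynamic limits \cite{KL}. Removing a squared gradient by a function of the solution is the idea behind the Cole--Hopf transform and its microscopic version in \cite{BG}.

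Section 2 states the results. Section 3 constructs the correctors and the counterterms and proves the a priori estimates. Section 4 contains the proofs of the theorems.

\smallskip
\noindent{\bf Notations:} We write $\jb x=1+|x|$, $\theta_xh=h(x+\cdot)$ and $P_t=e^{t\Delta}$, with kernel $p_t$. Periodic functions are regarded as functions on $\R$, and $(\cdot,\cdot)$ is the scalar product of $L^2(\T)$. For $k\in\mathbb N$,
\[
\|h\|_k=\sup_x\jb x^{-k}|h(x)|,\qquad \|h\|_{k,1}=\int_\R\jb x^{-k}|h(x)|\,dx .
\]
The norm of $L^p(\Omega)$ is $\|\cdot\|_{L^p}$, and $2\le p<\infty$ is arbitrary. For a random field $A$ and a deterministic $\delta>0$, we write $A\prec\delta$ if $\mathbb P(\sup|A|/\delta>\eps^{-\varrho})\to0$ for every $\varrho>0$. The supremum is over all variables, with time restricted by the stopping time $\tau$ of Section 3.1. Constants $C$ never depend on $\eps$.

\section{Assumptions and main results}

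We denote the arguments of $f,b,g$ by $(a,y)\in\R\times\R^d$ and assume:
\begin{itemize}
\item[(A1)] $f,b,g$ are smooth. They and each of their derivatives grow at most polynomially in $y$, locally uniformly in $a$.
\item[(A2)] For every $R$ there is $m>0$ such that $z\cdot\p_yg(a,y)z\le-m|z|^2$ for $|a|\le R$ and $y,z\in\R^d$.
\end{itemize}
For a \emph{number} $a$, let $V^a$ be the stationary solution of the frozen equation on the whole line,
\begin{equation}\label{frozen}
\p_tV^a=\nu\Delta V^a+g(a,V^a)+\xi,\qquad (t,x)\in\R^2,
\end{equation}
where $\xi$ is a white noise on $\R^2$; see Section 3.1. Put $B^a=b(a,V^a)$. The centering condition is
\begin{itemize}
\item[(A3)] $\E B^a(0,0)=0$ for all $a\in\R$.
\end{itemize}
It can always be arranged by subtracting a smooth function of $a$ from $b$. The coefficients of \eqref{limit} are
\begin{equation}\label{coef}
\begin{gathered}
\bar f(a)=\E f(a,V^a(0,0)),\qquad \Sigma(a)=\lim_{r\to\infty}\E\big[B^a(0,0)\,\xi([-r,r]^2)\big],\\
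\sigma^2(a)=\int_{\R^2}\E\big[B^a(0,0)B^a(t,x)\big]\,dt\,dx,\qquad \Upsilon=\sqrt{\sigma^2-|\Sigma|^2}.
\end{gathered}
\end{equation}
By Lemma \ref{gk}, $\bar f,\Sigma,\Upsilon$ are well defined and locally Lipschitz. Hence \eqref{limit} has a pathwise unique maximal solution in the sense of Walsh \cite{Wa}. It is global if these functions grow at most linearly.

Throughout, $X_0$ and $Y_0$ are deterministic, $Y_0$ is continuous, and $X_0\in C^\alpha(\T)$ for every $\alpha<1/2$. We identify $W$ with a Brownian sheet.

\begin{theorem}\label{main}
Assume (A1)--(A3). There are $c_1,c_2,c_3\in C^\infty(\R)$, depending only on $b,g,\nu$, with the following property. Let $C_\eps$ be given by \eqref{counter}, and suppose that \eqref{limit} a.s.\ does not explode on $[0,T]$. Then, with probability tending to one, the solution of \eqref{sys} exists on $[0,T]$, and
\[
(X^\eps,W)\longrightarrow(\bar X,W)\quad\text{in law, for the uniform topology on }[0,T]\times[0,1].
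\]
If $\Upsilon\equiv0$, which holds when $b$ and $g$ are affine in $y$, then $X^\eps\to\bar X$ uniformly in probability. The leading counterterm is
\begin{equation}\label{c1}
c_1(a)=\int_0^\infty\E\Big[\p_ab(a,V^a_t(0))\,P_tB^a_0(0)+\p_yb(a,V^a_t(0))\cdot\eta_t(0)\Big]\,dt,
\end{equation}
where $\p_t\eta_t=\nu\Delta\eta_t+\p_yg(a,V^a_t)\eta_t+\p_ag(a,V^a_t)P_tB^a_0$ and $\eta_0=0$.
\end{theorem}

The divergent counterterms cannot be changed.

\begin{theorem}\label{need}
Assume (A1)--(A3), and let $\tilde X^\eps$ solve \eqref{sys} with other smooth functions $\tilde c_1,\tilde c_2,\tilde c_3$ in \eqref{counter}. Suppose that the first index $j$ with $\tilde c_j\not\equiv c_j$ is $1$ or $2$. If the ordinary differential equations $\p_t\hat X=(c_j-\tilde c_j)(\hat X)$, $\hat X(0,x)=X_0(x)$, have solutions on $[0,T]$ for all $x$, then
\[
\sup_{t\le T,\ x\in\T}\big|\tilde X^\eps(\eps^{(3-j)/4}t,x)-\hat X(t,x)\big|\longrightarrow0\quad\text{in probability}.
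\]
In particular, $\tilde X^\eps$ is not tight unless $c_j=\tilde c_j$ on the range of $X_0$.
\end{theorem}

\begin{remark}\label{rem}
(i) The slow equation has no noise of its own. All the noise in \eqref{limit} is created by the fast reaction, and its total intensity is $\sigma^2(\bar X)$.

(ii) The function $c_1$ is the analogue of the drift $\overline{B\cdot\nabla_x\Psi}$ in \cite{XY}. The first term of \eqref{c1} is of the It\^o--Stratonovich type found in \cite{HP}. The second is due to feedback. If $b$ and $g$ are odd in $y$, then $c_2=0$; see Section 3.3.

(iii) Consider the Langevin type example $d=1$, $b=y$, $g=-\gamma(a)y$ with $\gamma>0$ smooth. A Fourier computation gives
\[
\Sigma=\frac1\gamma,\qquad \Upsilon=0,\qquad c_1=-\frac{\gamma'}{4(\sqrt\nu+\sqrt{1+\nu})\,\gamma^{5/2}},\qquad c_2=0 .
\]
Thus feedback alone produces both multiplicative noise and a divergence. The assumptions also allow non-Gaussian environments such as $g=-\gamma(a)y-y^3$.

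(iv) We prove no rate of convergence, and the proof uses that $X^\eps$ is scalar. Theorem \ref{main} does not contain the results of \cite{XY,HP,CS}: the first has a different scaling, and the others allow non-Markovian noises and less regular data.
\end{remark}

\section{Preliminaries and a priori estimates}

\subsection{Preliminaries}
Put $\lambda=\eps^{1/4}$, $N=\lambda^{-2}$ and $(u,v)(t,x)=(X^\eps,Y^\eps)(\lambda^4t,\lambda^2x)$. Then
\begin{equation}\label{micro}
\p_tu=\Delta u+\lambda\beta(u,v),\qquad \p_tv=\nu\Delta v+g(u,v)+\xi^N,
\end{equation}
where $\xi^N$ is an $N$-periodic white noise, with filtration $(\cF_t)$, and
\[
\beta=\sum_{j=0}^3\lambda^j\beta_j,\qquad \beta_0=b,\quad\beta_1=-c_1,\quad\beta_2=-c_2,\quad\beta_3=f-c_3 .
\]
Until Section 3.3 the $c_j$ are arbitrary smooth functions.

Let $\mathsf A,\mathsf F,\eta$ be continuous, with polynomial growth in $x$, and let $z\cdot\mathsf Az\le-m|z|^2$. If $\p_t\eta=\nu\Delta\eta+\mathsf A\eta+\mathsf F$, the Feynman--Kac formula gives
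\begin{equation}\label{fk}
|\eta_t|\le e^{-mt}P_{\nu t}|\eta_0|+\int_0^te^{-m(t-s)}P_{\nu(t-s)}|\mathsf F_s|\,ds .
\end{equation}
To compare noises, we realize $\xi^N$ as the periodic extension of $\xi^\infty=\xi$ from $[-N/2,N/2)$. Let $Z^N$ solve $\p_tZ=\nu\Delta Z-Z+\xi^N$ with $Z_0=0$, and let $\square_{t,x}=[t,t+1]\times[x,x+1]$. Uniformly in $N\in[1,\infty]$, $t$ and $x$,
\begin{equation}\label{Z}
\Big\|\sup_{\square_{t,x}}|Z^N|\Big\|_{L^p}\le C,\qquad \Big\|\sup_{\square_{t,x}}|Z^N-Z^\infty|\Big\|_{L^p}\le CN^{-2}\jb x^2 .
\end{equation}
These are standard Gaussian estimates. For $|x|\ge N/4$ the second follows from the first. For $|x|\le N/4$ the difference has variance exponentially small in $N$.

Suppose that $|u|\le R$, and choose $q_0\ge1$ with $|g(a,y)|\le C(1+|y|)^{q_0}$ for $|a|\le R$. The function $v-Z^N$ solves a linear equation as above, with $\mathsf A$ an average of values of $\p_yg$ and $\mathsf F=g(u,Z^N)+Z^N$. Hence
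\begin{equation}\label{vb}
|v_t|\le|Z^N_t|+e^{-mt}P_{\nu t}|v_0|+C\int_0^te^{-m(t-s)}P_{\nu(t-s)}(1+|Z^N_s|)^{q_0}\,ds .
\end{equation}
Differences and difference quotients of solutions also satisfy \eqref{fk}. This gives existence (by cutting off the data), uniqueness and smooth dependence on parameters for the fast equation, in the class of functions of polynomial growth. Sending the initial time to $-\infty$ gives $V^a$. Its law is invariant under shifts and under $x\mapsto-x$. It is smooth in $a$, and each $\p_a^jV^a$ satisfies the first bound in \eqref{Z}, locally uniformly in $a$. If $\hat v$ solves \eqref{frozen} with noise $\xi^N$ and $\hat v_{-S}=0$, then \eqref{fk}, \eqref{Z} and H\"older's inequality give
\begin{equation}\label{vV}
\Big\|\sup_{\square_{t,x}}|\hat v-V^a|\Big\|_{L^p}\le C\big(e^{-m(t+S)}+N^{-2}\jb x^2\big),\qquad t\ge-S,\ |a|\le R .
\end{equation}

Let $\cX$ be the space of continuous pairs $U=(u,v)$ on $\R$ with $u$ bounded and $\jb U:=1+\|v\|_1<\infty$.

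\begin{definition}\label{obs}
An \emph{observable} is a function $O:\cX\to\R$ which is smooth on finite dimensional affine subspaces and has the following property. For all $n\ge0$ and $R$ there is $q$ such that, for every $k$,
\[
|D^nO(U)(h_1,\dots,h_n)|\le C_{n,R,k}\jb U^q\prod_{i=1}^n\|h_i\|_k\qquad\text{if }\|u\|_\infty\le R .
\]
The set of observables is denoted by $\cA$. We put $\bar O(a)=\E O(a,V^a_0)$, which is a smooth function of $a$. We call $O$ \emph{even} if it is invariant under $U\mapsto U(-\cdot)$.
\end{definition}

Since $k$ is arbitrary, $O$ depends only weakly on the values of $U$ far from the origin. By cutting off, $D^nO(U)$ extends uniquely to continuous directions of polynomial growth, with the same bounds. We identify $\beta_j$ with the observable $\beta_j(u(0),v(0))$. We write $D_uO\cdot\beta_j$ for the derivative of $O$ in $u$ in the direction $x\mapsto\beta_j(u(x),v(x))$. This is again an observable, and it is even if $O$ is.

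Let $\Phi^N_tU=(P_tu,v_t)$ be the flow of \eqref{micro} on $\cX$ with the term $\lambda\beta$ deleted. Put $\cT^N_tO(U)=\E O(\Phi^N_tU)$ and $\cT_t=\cT_t^\infty$.

\begin{lemma}\label{semi}
Let $O\in\cA$, $n\ge0$ and $R>0$. There is $q$ such that, for every $k$, the following bounds hold uniformly in $N\in[1,\infty]$, $t>0$ and $\|u\|_\infty\le R$.

(i) $|D^n\cT^N_tO(U)(h_1,\dots,h_n)|\le C\jb t^C\jb U^q\prod_i\|h_i\|_k$.

(ii) If the $u$-component of $h_1$ is zero, the factor $\|h_1\|_k$ can be replaced by
\[
e^{-mt}\min\big(\|h_1\|_k,\,t^{-1/2}\|h_1\|_{k,1}\big).
\]

(iii) For $t\le1$, (i) and (ii) hold for $\cT_t^NO-\cT_tO$ with an additional factor $N^{-2}$.
\end{lemma}

\begin{proof}
By \eqref{Z}, $\zeta=1+\sup_{t,x}|Z^N(t,x)|^{q_0}/(\jb t\jb x)$ has all moments, uniformly in $N$. By \eqref{vb}, $\jb{\Phi^N_tU}\le C\jb t\zeta\jb U$. We also have
\[
\|P_th\|_k\le C\jb t^{k/2}\min\big(\|h\|_k,\,t^{-1/2}\|h\|_{k,1}\big).
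\]
The derivative $D^nv_t(h_1,\dots,h_n)$ solves the linear equation with $\mathsf A=\p_yg(\Phi_t^NU)$. Its initial value is the $v$-component of $h_1$ if $n=1$, and zero if $n>1$. Each term of its source is a derivative of $g$ multiplied by heat flows of $u$-components of the $h_i$ and by derivatives of $v_t$ of lower order. Each $h_i$ occurs exactly once in each term. Induction and \eqref{fk} give
\[
\|D^n\Phi^N_t(U)(h_1,\dots,h_n)\|_{k'}\le C\jb t^C(\zeta\jb U)^q\prod_i\|h_i\|_k
\]
for some $k'$. The exponent $q$ comes only from the growth of the derivatives of $g$, so it does not depend on $k$.

Suppose that $h_1$ has no $u$-component. For $n=1$ there is no source, which gives the factor in (ii). For $n>1$ each source term contains a lower order derivative involving $h_1$. The factor is preserved because $\int_0^te^{-m(t-s)}e^{-ms}s^{-1/2}ds=2t^{1/2}e^{-mt}$.

The chain rule applies to $O\circ\Phi^N_t$, since the Taylor remainders of $O$ are controlled in every norm $\|\cdot\|_{k'}$. Taking expectations proves (i) and (ii).

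For (iii), replace $Z^N$ by $Z^\infty+s(Z^N-Z^\infty)$, $s\in[0,1]$, and treat $\p_s$ as one more direction in the induction. It contributes the factor $\sup_{t\le1}\|Z^N_t-Z^\infty_t\|_3$, whose $L^p$ norm is $O(N^{-2})$ by \eqref{Z}.
\end{proof}

A \emph{corrector} is an observable of the form
\[
\Psi=\int_0^1\cT_r\Theta\,dr+\Xi(P_{1/2}u),\qquad \Theta,\Xi\in\cA,\quad\Xi\text{ independent of }v .
\]
The uncoupled generator acts on it by
\[
\cL_0\Psi=\cT_1\Theta-\Theta+D\Xi(P_{1/2}u)\,\Delta P_{1/2}u\ \in\cA .
\]
We define $\Psi^N$ and $\cL_0^N\Psi^N$ by the same formulas with $\cT^N$ in place of $\cT$. By Lemma \ref{semi}(ii), the functional $D_v\Psi^N(U)$ has a density $G^N(U;\cdot)$, and for every $k$
\begin{equation}\label{G}
|G^N(U;z)|\le C\jb U^q\jb z^{-k}.
\end{equation}
The derivatives of $G^N$ in $U$ obey similar bounds.

Fix $T>0$ and $R>\|X_0\|_\infty$. Let $\tau$ be the minimum of $T\lambda^{-4}$ and the first time at which $\|u_t\|_\infty=R$. After $\tau$ we delete the term $\lambda\beta$ from \eqref{micro}. By the maximum principle and \eqref{vb}, $U_t=(u_t,v_t)$ then exists for all $t$, with $|u|\le R$. By \eqref{Z}, \eqref{vb} and a union bound over unit squares,
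\begin{equation}\label{mom}
\sup_{t,x}\|\jb{\theta_xU_t}\|_{L^p}\le C,\qquad v\prec1 .
\end{equation}
For an observable we write $O(t,x)=O(\theta_xU_t)$. Thus $O\prec1$.

\begin{lemma}\label{ito}
For every corrector $\Psi$, every $x$ and $t\le\tau$,
\[
\Psi^N(t,x)=\Psi^N(0,x)+\int_0^t\big[\cL_0^N\Psi^N+\lambda D_u\Psi^N\cdot\beta\big](s,x)\,ds+M(t,x),
\]
where $M(t,x)=\int_0^t\int_\R G^N(\theta_xU_s;z-x)\cdot\xi^N(ds,dz)$.
\end{lemma}

\begin{proof}
Take $x=0$ and a partition $(t_i)$ of mesh $h$. On $[t_i,t_{i+1}]$ let $\tilde U$ be the uncoupled flow started from $U_{t_i}$, driven by the same noise. The increment of $\Psi^N(U)$ equals
\[
\big[\Psi^N(U_{t_{i+1}})-\Psi^N(\tilde U_{t_{i+1}})\big]+\int_0^h\cT^N_r\cL^N_0\Psi^N(U_{t_i})\,dr+\big[\Psi^N(\tilde U_{t_{i+1}})-\cT^N_h\Psi^N(U_{t_i})\big].
\]
At time $t_{i+1}$ we have $u-\tilde u=\lambda\int_{t_i}^{t_{i+1}}1_{s\le\tau}P_{t_{i+1}-s}\beta(U_s)\,ds$, and $v-\tilde v=O(h^2)$ by \eqref{fk}. So the first two terms sum to the two drifts as $h\to0$.

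By the Clark--Ocone formula \cite{Nu} and the Markov property, the third term is the It\^o integral of the density of $D_v\cT^N_{t_{i+1}-s}\Psi^N(\tilde U_s)$. Now $D_v\cT^N_r\Psi^N=\int_r^{1+r}D_v\cT^N_s\Theta\,ds$. By Lemma \ref{semi}(ii), these densities converge to $G^N(U_s;\cdot)$ and are dominated as in \eqref{G}. The third terms therefore sum to $M$.
\end{proof}

For a deterministic periodic function $\varphi$, the stochastic Fubini theorem gives
\begin{equation}\label{H}
\begin{gathered}
\int_0^t\!\!\int_0^N\varphi(s,x)\,M(ds,x)\,dx=\int_0^t\!\!\int_0^NH(s,z)\cdot\xi^N(ds,dz),\\
H(s,z)=\int_\R\varphi(s,x)\,G^N(\theta_xU_s;z-x)\,dx .
\end{gathered}
\end{equation}
By \eqref{G}, \eqref{mom} and the Burkholder, Minkowski and Young inequalities,
\begin{equation}\label{bdg}
\Big\|\int_0^{t\wedge\tau}\!\!\int_0^N\varphi(s,x)\,M(ds,x)\,dx\Big\|_{L^p}\le C\|\varphi\|_{L^2([0,t]\times[0,N])} .
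\end{equation}

\subsection{Poisson equation}
Let $\cI_j$ be the set of observables $K$ which do not depend on $v$ and satisfy
\[
|K(u)|\le C_R\|u-u(0)\|_1^j\qquad\text{for }\|u\|_\infty\le R .
\]
Equivalently, the derivatives of $K$ of order less than $j$ vanish at constant functions. We write $\p J(U)=\frac{d}{dx}J(\theta_xU)|_{x=0}$. This will be used only for observables $J$ that are smooth functions of $P_{1/2}u$, and then $\p J\in\cA$. Finally, put $\Pi O(u,v)=O(u,0)$.

\begin{proposition}\label{poisson}
For every even $O\in\cA$ there are an even corrector $\Psi$, $J\in\cI_1$ and $K\in\cI_3$ such that
\begin{equation}\label{dec}
O=\bar O(u(0))-\cL_0\Psi+\p J+K .
\end{equation}
Moreover, $\Psi-\sum_{l\ge0}\int_0^1\cT_r(1-\Pi)\cT_lO\,dr$ does not depend on $v$.
\end{proposition}

\begin{proof}
\emph{Step 1: removing $v$.} We have $(1-\Pi)\cT_lO=\int_0^1D_v\cT_lO(u,sv)\,v\,ds$. By Lemma \ref{semi}(ii), this function and its derivatives decay exponentially in $l$. Hence
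\[
\Theta=\sum_{l\ge0}(1-\Pi)\cT_lO\in\cA .
\]
The operator $\cT_1$ preserves functions of $u$, so $(1-\Pi)\cT_1\Theta=\Theta-(1-\Pi)O$. Therefore
\[
O=(1-\cT_1)\Theta+\Gamma,\qquad \Gamma=\Pi(O+\cT_1\Theta).
\]
The observable $\Gamma$ is even and depends only on $u$. Evaluating at $(a,V_0^a)$ and taking expectations gives $\Gamma(a)=\bar O(a)$. Thus $\Gamma_1=\Gamma-\bar O(u(0))$ belongs to $\cI_1$. With $\bar u=P_1u$ we obtain
\[
O=\bar O(u(0))+(1-\cT_1)(\Theta+\Gamma_1)+\Gamma_1(\bar u).
\]
The middle term equals $-\cL_0\int_0^1\cT_r(\Theta+\Gamma_1)\,dr$. It remains to treat $\Gamma_1(\bar u)$.

Put $a=\bar u(0)$, $\phi=\bar u-a$, $w=\bar u'$ and $Ih(x)=\int_0^xh$. The values of $w$ and of its derivatives at any point $r$ belong to $\cI_1$, with constants polynomial in $r$. Write $O\sim O'$ if $O-O'=\p J+K$ with $J\in\cI_1$ and $K\in\cI_3$. For a smooth function $\alpha$ and $E\in\cI_2$,
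\begin{equation}\label{leib}
\alpha(a)\,\p E=\p\big(\alpha(a)E\big)-\alpha'(a)w(0)E\sim0 .
\end{equation}
By Taylor's formula,
\[
\Gamma_1(\bar u)\sim\ell_a(\phi)+\mathsf q_a(\phi,\phi),\qquad \ell_a=D\Gamma_1(a),\quad \mathsf q_a=\tfrac12D^2\Gamma_1(a).
\]

\emph{Step 2: the linear term.} Let $\ell_a'=\p_a\ell_a$ and $\mathrm{id}(x)=x$. Differentiating under shifts gives
\[
\p\big[\ell_a(I\phi)\big]=\ell_a(\phi)-w(0)\ell_a(\mathrm{id})+w(0)\ell'_a(I\phi).
\]
Since $\Gamma_1$ is even, $\ell_a(\mathrm{id})=0$. Hence $\ell_a(\phi)\sim-w(0)\ell'_a(I\phi)$, which is quadratic in $w$.

\emph{Step 3: the quadratic terms.} We have $\phi=Iw$ and $\|Ih\|_k\le\|h\|_{k,1}$. Bounded linear and bilinear forms on weighted $L^1$ spaces have kernels in the dual weighted $L^\infty$ spaces. Consequently
\[
\Gamma_1(\bar u)\sim\iint n^{(2)}_a(r,s)\,w(r)w(s)\,dr\,ds+\int n_a^{(1)}(r)\,w(0)w(r)\,dr .
\]
The kernels, and their derivatives in $a$, are bounded and decay faster than any power. Next,
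\[
w(r)w(s)-w(0)w(s-r)=\p\int_0^rw(z)w(z+s-r)\,dz .
\]
By \eqref{leib}, we may replace $w(r)w(s)$ by $w(0)w(s-r)$ under the integral. Taking $s=0$, we may also replace $w(0)w(r)$ by $w(0)w(-r)$. Hence
\[
\Gamma_1(\bar u)\sim\int n_a(r)\,w(0)w(r)\,dr
\]
with a kernel $n_a$ of the same kind which is even in $r$. Define
\[
\mu(a)=\int n_a(r)\,dr,\qquad \psi_a(r)=\int_{|r|}^\infty(s-|r|)\,n_a(s)\,ds .
\]
Then $\psi_a$ decays rapidly and $\p_r^2\psi_a=n_a-\mu(a)\delta_0$. So
\begin{equation}\label{two}
\Gamma_1(\bar u)\sim\mu(a)w(0)^2+\int\psi_a(r)\,w(0)w''(r)\,dr .
\end{equation}

Choose $F$ with $F''=\mu$, and consider the correctors
\[
\Xi_1=F(a),\qquad \Xi_2=\frac12\int\psi_a(r)\,w(0)w(r)\,dr .
\]
Under the heat flow, $a$ has time derivative $w'(0)$ and $w$ has time derivative $w''$. Therefore
\[
\cL_0\Xi_1=F'(a)w'(0)=\p\big[F'(a)w(0)\big]-\mu(a)w(0)^2\sim-\mu(a)w(0)^2
\]
and
\[
\cL_0\Xi_2\sim\frac12\int\psi_a(r)\big[w''(0)w(r)+w(0)w''(r)\big]dr\sim\int\psi_a(r)\,w(0)w''(r)\,dr .
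\]
In the last step we used \eqref{leib} and $w''(0)w(r)-w(0)w''(r)=\p[w'(0)w(r)-w(0)w'(r)]$.

By \eqref{two}, $\Gamma_1(\bar u)\sim\cL_0(\Xi_2-\Xi_1)$, which proves \eqref{dec}. Averaging \eqref{dec} with its reflection makes $\Psi$ even and leaves $\Theta$ unchanged.
\end{proof}

\subsection{Effective coefficients and counterterms}
Let $\Psi_0,J_0,K_0$ be given by Proposition \ref{poisson} for $O=\beta_0$. Let $\cG_t(U;\cdot)$ be the density of $D_v\cT_t\beta_0(U)$. The density of $D_v\Psi_0$ is $G_0=\int_0^\infty\cG_t\,dt$. Put
\[
\cH(U)=\int G_0(U;z)\,dz,\qquad \cQ(U)=\iint G_0(U;z)\cdot G_0(\theta_rU;z-r)\,dz\,dr .
\]
Both $\cQ$ and the components of $\cH$ are observables. Indeed, $\jb{\theta_rU}\le\jb r\jb U$ and $\|\theta_rh\|_k\le\jb r^k\|h\|_k$. Since $q$ does not depend on the weight in \eqref{G}, these powers of $\jb r$ are absorbed by the decay of $G_0$.

We also need the stationary profile of the increments of $u/\lambda$. It is defined by
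\[
\chi^a(0)=0,\qquad (\chi^a)'(z)=\int_0^\infty\p_xP_sB^a_{-s}(z)\,ds .
\]

\begin{lemma}\label{gk}
(i) We have $\bar\cQ=\sigma^2$, $\bar\cH=\Sigma$ and $|\Sigma|^2\le\sigma^2$. The functions $\bar f,\Sigma,\sigma^2$ are smooth, and $\Upsilon$ is locally Lipschitz. If $b$ and $g$ are affine in $y$, then $\Upsilon=0$.

(ii) The integral defining $(\chi^a)'(z)$ converges in $L^p$. Its part over $[S,\infty)$ has $L^p$ norm at most $CS^{-1/4}$, for $S\ge1$ and $|a|\le R$. Moreover $\E\chi^a=0$, and
\[
\kappa(a)=\tfrac16\,\E\,D^3K_0(a)(\chi^a,\chi^a,\chi^a)
\]
is a smooth function of $a$.
\end{lemma}

\begin{proof}
By (A3) and the Clark--Ocone formula,
\begin{equation}\label{co}
B^a(t,x)=\int_{-\infty}^t\int_\R\cG_{t-s}(a,\theta_xV^a_s;z-x)\cdot\xi(ds,dz).
\end{equation}
By Lemma \ref{semi}(ii), $\cG_t(a,V_0^a;z)$ and each of its derivatives in $a$ has $L^p$ norm at most $Ct^{-1/2}e^{-mt/2}\jb z^{-2}$. This bound is integrable in $(t,z)$.

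(i) Apply the It\^o isometry to \eqref{co} and use stationarity. The integrals converge absolutely, and
\[
\sigma^2(a)=\int_0^\infty\!\!\int_0^\infty\!\!\iint\E\big[\cG_{s}(a,V^a_0;z)\cdot\cG_{s'}(a,\theta_xV^a_0;z-x)\big]\,dz\,dx\,ds\,ds'=\bar\cQ(a).
\]
In the same way $\Sigma=\bar\cH$. In particular these functions are smooth. For squares $\mathsf S$ increasing to $\R^2$,
\[
|\mathsf S|^{-1}\E\Big(\int_{\mathsf S}B^a\Big)^2\to\sigma^2(a),\qquad |\mathsf S|^{-1}\E\Big[\xi(\mathsf S)\int_{\mathsf S}B^a\Big]\to\Sigma(a).
\]
Bessel's inequality gives $|\Sigma|^2\le\sigma^2$. The square root of a nonnegative $C^2$ function is locally Lipschitz. In the affine case $G_0(a,v;\cdot)$ does not depend on $v$, so $\bar\cQ=|\bar\cH|^2$.

(ii) By \eqref{co} and the Burkholder, Minkowski and Young inequalities,
\[
\Big\|\int_{\R^2}\varphi\,\p_a^jB^a\Big\|_{L^p}\le C\|\varphi\|_{L^2(\R^2)},\qquad j\ge0 .
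\]
On $[1,\infty)$ we use this with $\|\p_xp_s\|_{L^2(\R)}^2=Cs^{-3/2}$. On $[0,1]$ we use $\|\p_xp_s\|_{L^1(\R)}=Cs^{-1/2}$. This proves the convergence and the tail bound, also for the derivatives in $a$. Since $\|\chi^a\|_2\le\|(\chi^a)'\|_{2,1}$, the map $a\mapsto\chi^a$ is smooth in the norm $\big\|\|\cdot\|_2\big\|_{L^p}$. The remaining claims follow.
\end{proof}

We now define the counterterms. Put $O_0=\beta_0$ and, for $j=1,2,3$,
\begin{equation}\label{rec}
O_j=\beta_j+\sum_{i<j}D_u\Psi_i\cdot\beta_{j-1-i}.
\end{equation}
At each stage, $\Psi_j,J_j,K_j$ are given by Proposition \ref{poisson} for the even observable $O_j$. The sum in \eqref{rec} involves only $c_1,\dots,c_{j-1}$, and $\beta_j$ contains the term $-c_j(u(0))$. So the conditions
\begin{equation}\label{choice}
\bar O_1=0,\qquad\bar O_2=0,\qquad\bar O_3+\kappa=\bar f
\end{equation}
determine smooth functions $c_1,c_2,c_3$, one after another. They do not depend on $f$ or $\eps$. By (A3), we also have $\bar O_0=0$.

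In particular, $c_1(a)=\E[D_u\Psi_0(a,V_0^a)B^a_0]$. Parts of $\Psi_0$ that do not depend on $v$ contribute nothing, because $\E B_0^a=0$. Hence
\[
c_1(a)=\int_0^\infty\E\big[D_u\cT_t\beta_0(a,V^a_0)B^a_0\big]\,dt .
\]
The integrand decays exponentially, since $\cT_t\beta_0$ may be replaced by $(1-\Pi)\cT_t\beta_0$. The chain rule turns this formula into \eqref{c1}.

If $b$ and $g$ are odd in $y$, the construction respects parity under $v\mapsto-v$. Then $\Psi_0$ is odd in $v$, $\Psi_1$ is even in $v$, and the sum in \eqref{rec} for $j=2$ is odd in $v$. Thus $c_2=0$.

\subsection{Moment estimates}
Put
\[
\Psi=\sum_{j=0}^3\lambda^j\Psi_j,\qquad J=\sum_{j=0}^3\lambda^jJ_j,\qquad K=\sum_{j=0}^3\lambda^jK_j .
\]
From now on, $G^N$ and $M$ refer to this $\Psi$. By \eqref{rec}, and then by \eqref{dec},
\[
\beta+\lambda D_u\Psi\cdot\beta+O(\lambda^4)=\sum_{j=0}^3\lambda^jO_j=\lambda^3\bar O_3(u(0))-\cL_0\Psi+\p J+K .
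\]
By Lemma \ref{semi}(iii), replacing $\Psi$ and $\cL_0\Psi$ by $\Psi^N$ and $\cL_0^N\Psi^N$ costs $O(N^{-2})=O(\lambda^4)$. Lemma \ref{ito} then gives, for $t\le\tau$,
\begin{equation}\label{key}
\int_0^t\beta(s,x)\,ds=\Psi^N(0,x)-\Psi^N(t,x)+M(t,x)+\int_0^t\big[\p_xJ+K+\lambda^3\bar O_3(u)+\lambda^4\cR\big](s,x)\,ds,
\end{equation}
where $|\cR(t,x)|\le C\jb{\theta_xU_t}^q$, so that $\cR\prec1$. For $r\ge1$ define
\[
\cM_r(t,\cdot)=\int_0^{t\wedge\tau}P_{t+r-s}M(ds,\cdot).
\]
Inserting \eqref{key} in Duhamel's formula and integrating by parts in time, we get, for $t\le\tau$,
\begin{equation}\label{mild}
\begin{split}
P_ru_t=P_{t+r}u_0&+\lambda\Big[P_{t+r}\Psi^N(0)-P_r\Psi^N(t)-\int_0^t\Delta P_{t+r-s}\Psi^N(s)\,ds\Big]+\lambda\cM_r(t)\\
&+\lambda\int_0^tP_{t+r-s}\big[\p_xJ+K+\lambda^3\bar O_3(u)+\lambda^4\cR\big](s)\,ds .
\end{split}
\end{equation}

\begin{lemma}\label{grad}
Let $S=\lambda^{-1/4}$. Then $\|\theta_xu_t-u_t(x)\|_1\prec\lambda$ and $\p_xP_Su_t\prec\lambda S^{-1/4}$. Consequently $J\prec\lambda$ and $K\prec\lambda^3$.
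\end{lemma}

\begin{proof}
Let $r\in\{1,S\}$. The periodized heat kernel satisfies $\|\p_xp_s\|^2_{L^2([0,N])}\le Cs^{-3/2}$. So \eqref{bdg} gives $\|\p_x\cM_r(t,x)\|_{L^p}\le Cr^{-1/4}$. It also bounds the increments of $\p_x\cM_r$ within a unit square by $Cr^{-1/4}(|t-t'|^{1/2}+|x-x'|)$ in $L^p$. Kolmogorov's criterion and a union bound over $O(\lambda^{-6})$ squares give $\p_x\cM_r\prec r^{-1/4}$. The regularity of $X_0$ gives $\p_xP_{t+r}u_0\prec\lambda r^{-1/4}$.

Let $\omega(t)=\sup_{s\le t,\,x}\|\theta_xu_s-u_s(x)\|_1$. Up to time $t$ we have $|J|\le C\omega(t)$ and $|K|\le C\omega(t)^3$. Differentiate \eqref{mild} in $x$, and use $\|\p_x^jp_s\|_{L^1(\R)}\le Cs^{-j/2}$ and $t\le T\lambda^{-4}$. We find a random variable $\Lambda\prec1$ such that
\begin{equation}\label{gr}
\|\p_xP_ru_t\|_\infty\le\Lambda\big(\lambda r^{-1/4}+\lambda\omega(t)+\lambda^{-1}\omega(t)^3+\lambda^2\big),\qquad t\le\tau .
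\end{equation}
Since $\beta\prec1$, we have $u_t-P_1u_{t-1}\prec\lambda$ for $t\ge1$, and $u_t-P_tu_0\prec\lambda$ for $t\le1$. Using \eqref{gr} with $r=1$ and enlarging $\Lambda$, we obtain
\[
\omega(0)\le\Lambda\lambda,\qquad\omega(t)\le\Lambda\big(\lambda+\lambda\omega(t)+\lambda^{-1}\omega(t)^3\big),\qquad t\le\tau .
\]
Suppose that $\Lambda\le\lambda^{-1/10}$ and $\lambda$ is small. If $\omega(t)=2\Lambda\lambda$, the right-hand side equals $\Lambda\lambda(1+2\Lambda\lambda+8\Lambda^3\lambda)<2\Lambda\lambda$, which is impossible. Since $\omega$ is continuous, $\omega(\tau)<2\Lambda\lambda$. This proves the first claim. The second follows from \eqref{gr} with $r=S$.
\end{proof}

\section{Diffusion approximation}

\subsection{Local equilibrium}
We return to the original variables. For a field $A$, put $A^\eps(t,x)=A(\lambda^{-4}t,\lambda^{-2}x)$, and put $\tau^\eps=\lambda^4\tau$.

\begin{lemma}\label{lln}
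Let $(A,\alpha)$ be $(\lambda^{-1}J,0)$, or $(\lambda^{-3}K,\kappa)$, or $(O,\bar O)$ with $O\in\cA$. For $\varphi\in C(\T)$ and $i\in\{0,1\}$, the quantities
\[
\int_0^t\big(A^\eps_s-\alpha(X_s^\eps),\varphi\big)\,ds\qquad\text{and}\qquad\int_0^t\p_x^iP_{t+\eps-s}\big[A_s^\eps-\alpha(X^\eps_s)\big](x)\,ds
\]
tend to zero in probability, uniformly in $t\le\tau^\eps$ and $x\in\T$.
\end{lemma}

\begin{proof}
\emph{Step 1: freezing the slow variable.} We work in the variables of \eqref{micro}. Given $x$ and $t\ge S=\lambda^{-1/4}$, put $t_0=t-S$ and $a=u(t_0,x)$. Let $\hat v$ solve \eqref{frozen} on $[t_0,t]$, with parameter $a$, noise $\xi^N$ and $\hat v_{t_0}=0$. Define $\hat\chi$ by
\[
\hat\chi(0)=0,\qquad\hat\chi'(z)=\int_{t_0}^t\p_xP_{t-s}b(a,\hat v_s)(x+z)\,ds .
\]
In the three cases, let $\hat A(t,x)$ be respectively
\[
DJ_0(a)\hat\chi,\qquad\tfrac16D^3K_0(a)(\hat\chi,\hat\chi,\hat\chi),\qquad O(a,\theta_x\hat v_t).
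\]

Let $t\le\tau$ and $s\in[t_0,t]$. Lemma \ref{grad} and Duhamel's formula give $u_s(x+z)-a\prec\lambda S\jb z$. The bound \eqref{vb}, started at time $t_0$, gives $\hat v\prec1$ uniformly in $(t,x)$. By \eqref{fk},
\[
|v_s-\hat v_s|(x+z)+|\beta(u_s,v_s)-b(a,\hat v_s)|(x+z)\prec e^{-m(s-t_0)}+\lambda S\jb z .
\]
Now $u_t=P_Su_{t_0}+\lambda\int_{t_0}^tP_{t-s}\beta(u_s,v_s)\,ds$. The gradient of the first term is controlled by Lemma \ref{grad}. Hence
\[
\big\|\lambda^{-1}\big(\theta_xu_t-u_t(x)\big)-\hat\chi\big\|_2\prec S^{-1/4}+S^{-1/2}+\lambda S^2\prec\lambda^{1/16}.
\]
By Lemma \ref{grad}, $\lambda^{-1}(J-J_0)\prec\lambda$ and $\lambda^{-3}(K-K_0)\prec\lambda$. Taylor's formula at the constant function $u_t(x)$, together with $u_t(x)-a\prec\lambda S$, now shows in all three cases that
\begin{equation}\label{proxy}
A-\hat A\prec\lambda^{1/16}\qquad\text{on }[S,\tau].
\end{equation}

\emph{Step 2: the conditional mean.} The number $a$ is $\cF_{t-S}$-measurable. Apart from $a$, $\hat A$ depends only on the noise after $t-S$. So $\E[\hat A(t,x)\mid\cF_{t-S}]=\alpha_\lambda(a)$ for a deterministic function $\alpha_\lambda$. To compute it, fix $a$ and shift $(t,x)$ to the origin. By \eqref{vV} and Lemma \ref{gk}(ii),
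\begin{align*}
\|\hat\chi'(z)-(\chi^a)'(z)\|_{L^p}&\le CS^{-1/4}+C\int_0^Ss^{-1/2}\big(e^{-m(S-s)}+N^{-2}(\jb z^2+s)\big)ds\\
&\le CS^{-1/4}\jb z^2 .
\end{align*}
Thus $\|\hat\chi-\chi^a\|_4\to0$ in $L^p$, uniformly in $|a|\le R$. By \eqref{vV}, the same is true of $\|\hat v_0-V^a_0\|_3$. It follows that $\|\hat A\|_{L^2}\le C$ and that $\alpha_\lambda\to\alpha$ uniformly on $[-R,R]$. In the first case we used $\E\chi^a=0$.

\emph{Step 3: the fluctuations.} Put $E=\hat A-\alpha_\lambda(a)$ for $t\ge S$, and $E=A-\alpha(u)$ for $t<S$. By \eqref{proxy} and Step 2, $A-\alpha(u)-E\to0$ in probability, uniformly on $[0,\tau]$, and $E\prec1$. It is therefore enough to prove the lemma with $E$ in place of $A-\alpha(u)$.

For $n\ge1$, the variable $\int_{nS}^{(n+1)S}E(s,x)\,ds$ is $\cF_{(n+1)S}$-measurable, and its conditional mean given $\cF_{(n-1)S}$ is zero. So the even and the odd values of $n$ each give a sequence of martingale differences. Apply Doob's inequality to both, and bound the last incomplete block by the sum of squares over all blocks. This gives
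\[
\E\sup_{S\le t\le T\lambda^{-4}}\Big|\int_S^tE(s,x)\,ds\Big|^2\le C\lambda^{-4}S .
\]
Integrating in $x$ and rescaling, we get
\begin{equation}\label{prim}
\sup_{t\le\tau^\eps}\Big\|\int_0^tE^\eps_s\,ds\Big\|_{L^2(\T)}\prec\lambda^2S^{1/2}+\lambda^4S\prec\lambda .
\end{equation}
This proves the first assertion.

For the second, the range $t-s\le\lambda$ contributes $\prec\lambda^{1/2}$, because $E\prec1$. On the remaining range we integrate by parts in $s$. We use \eqref{prim} and
\[
\|\p_x^ip_r\|_{L^2(\T)}+r\|\p_r\p_x^ip_r\|_{L^2(\T)}\le Cr^{-3/4},\qquad r\le T+1 .
\]
The contribution of this range is $\prec\lambda\cdot\lambda^{-3/4}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Below, $o(1)$ denotes a term that tends to zero uniformly, in probability.

Let $\bar f_R,\Sigma_R,\Upsilon_R$ be the effective coefficients composed with the projection onto $[-R,R]$. They are bounded and Lipschitz. Let $\bar X^R$ solve \eqref{limit} with these coefficients. Let $X^{\eps,R}$ equal $X^\eps$ up to $\tau^\eps$, and let it follow the equation of $\bar X^R$ afterwards, with $\tilde W$ independent of $W$.

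\smallskip
\emph{Step 1: tightness.} Take $r=1$ in \eqref{mild}. We have $P_1u_t-u_t\prec\lambda$ by Lemma \ref{grad}. The terms containing $\Psi^N$ or $\cR$ are $\prec\lambda$. In the original variables, the other terms in the last integral become
\[
\int_0^tP_{t+\eps-s}\big[\p_x(\lambda^{-1}J^\eps_s)+\lambda^{-3}K^\eps_s+\bar O_3(X^\eps_s)\big]\,ds .
\]
By Lemma \ref{lln} and \eqref{choice}, this equals $\int_0^tP_{t-s}\bar f(X^\eps_s)\,ds+o(1)$. Continuing beyond $\tau^\eps$ by the semigroup property, we obtain on $[0,T]\times\T$
\[
X^{\eps,R}_t=P_tX_0+\int_0^tP_{t-s}\bar f_R(X^{\eps,R}_s)\,ds+\mathcal Z^\eps_t+o(1).
\]
Here $\mathcal Z^\eps$ is the sum of $\lambda\cM_1^\eps$ and the stochastic convolution over $[\tau^\eps,t]$. By \eqref{bdg} and the usual heat kernel bounds,
\begin{equation}\label{kol}
\|\mathcal Z^\eps_t(x)-\mathcal Z^\eps_{t'}(x')\|_{L^p}\le C\big(|t-t'|^{1/4}+|x-x'|^{1/2}\big),\qquad\mathcal Z^\eps_0=0 .
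\end{equation}
Hence $X^{\eps,R}$ is tight in $C([0,T]\times\T)$.

\smallskip
\emph{Step 2: the martingale problem.} Let $\varphi,\psi\in C^\infty(\T)$. For $t\le\tau^\eps$ put
\[
M^\eps_t(\varphi)=\lambda^3\int_0^N\varphi(\lambda^2x)\,M(\lambda^{-4}t,x)\,dx .
\]
After $\tau^\eps$, continue it by the stochastic integral in the equation for $X^{\eps,R}$. This martingale has bounded moments by \eqref{bdg}. Testing \eqref{key} against $\varphi$ and using Lemma \ref{lln}, we get
\[
M^\eps_t(\varphi)=(X^{\eps,R}_t-X_0,\varphi)-\int_0^t\big[(X^{\eps,R}_s,\Delta\varphi)+(\bar f_R(X^{\eps,R}_s),\varphi)\big]\,ds+o(1).
\]
By \eqref{H}, its quadratic variation for $t\le\tau^\eps$ is
\[
\lambda^6\int_0^{\lambda^{-4}t}\!\!\int_0^N\!\!\iint\varphi(\lambda^2x)\,\varphi(\lambda^2(x+r))\,G^N(\theta_xU_s;z)\cdot G^N(\theta_{x+r}U_s;z-r)\,dz\,dr\,dx\,ds .
\]
Replace $\varphi(\lambda^2(x+r))$ by $\varphi(\lambda^2x)$, and $G^N$ by $G_0$. By \eqref{G} and Lemma \ref{semi}(iii), the error is $\prec\lambda$. What remains is $\int_0^t(\cQ^\eps_s,\varphi^2)\,ds$. In the same way, the covariation with $W_t(\psi)=\int_0^t\int_\T\psi\,dW$ is $\int_0^t(\cH_s^\eps,\varphi\psi)\,ds+o(1)$. Lemmas \ref{lln} and \ref{gk} now give, for all $t\le T$,
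\begin{align*}
[M^\eps(\varphi)]_t&=\int_0^t\big((|\Sigma_R|^2+\Upsilon_R^2)(X^{\eps,R}_s),\varphi^2\big)\,ds+o(1),\\
[M^\eps(\varphi),W(\psi)]_t&=\int_0^t\big(\Sigma_R(X^{\eps,R}_s),\varphi\psi\big)\,ds+o(1).
\end{align*}

Let $(X,W)$ be a limit point in law of $(X^{\eps,R},W)$. The martingales and their brackets are uniformly integrable. Hence, in the filtration of $(X,W)$, the process
\[
\bar M_t(\varphi)=(X_t-X_0,\varphi)-\int_0^t\big[(X_s,\Delta\varphi)+(\bar f_R(X_s),\varphi)\big]\,ds
\]
is a continuous martingale, $W$ is a Brownian sheet, and the two bracket identities hold without error terms.

It follows that $dM'=d\bar M-\Sigma_R(X)\cdot dW$ is a martingale measure orthogonal to $W$, with intensity $\Upsilon_R^2(X)\,dt\,dx$. With an independent sheet $W'$, put
\[
d\tilde W=1_{\{\Upsilon_R(X)>0\}}\Upsilon_R(X)^{-1}dM'+1_{\{\Upsilon_R(X)=0\}}dW' .
\]
By L\'evy's theorem, $\tilde W$ is a Brownian sheet independent of $W$. So $X$ solves the equation of $\bar X^R$. This equation has a pathwise unique strong solution \cite{Wa}. Therefore $(X^{\eps,R},W)\to(\bar X^R,W)$ in law.

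\smallskip
\emph{Step 3: removing the localization.} On the event $\{\sup|X^{\eps,R}|<R\}$ we have $\tau^\eps=T$ and $X^{\eps,R}=X^\eps$. By the portmanteau theorem,
\[
\limsup_{\eps\to0}\mathbb P\big(\sup|X^{\eps,R}|\ge R\big)\le\mathbb P\big(\sup|\bar X^R|\ge R\big)=\mathbb P\big(\sup|\bar X|\ge R\big).
\]
The right-hand side tends to zero as $R\to\infty$. The counterterms do not depend on $R$, so the existence statement and the convergence in law follow.

If $\Upsilon\equiv0$, then $\bar X$ is a measurable function of $W$. Approximating this function in probability by continuous functions of $W$ shows that joint convergence in law implies convergence in probability. The remaining statements were proved in Section 3.3. \qed

\subsection{Proof of Theorem \ref{need}}
Run the recursion \eqref{rec} with the functions $\tilde c_i$. The observables $O_0,\dots,O_{j-1}$ are unchanged, and $\bar O_j=e:=c_j-\tilde c_j$. So \eqref{key} and \eqref{mild} hold with $\lambda^3\bar O_3$ replaced by $\lambda^je+O(\lambda^{j+1})$. Take $R>1+\sup|\hat X|$, and use the horizon $T\lambda^{-j-1}$ in the definition of $\tau$.

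The new drift adds at most $C\lambda^{j+1}\lambda^{-(j+1)/2}\le C\lambda$ to \eqref{gr}. The proof of Lemma \ref{grad} therefore still gives $\omega(\tau)\prec\lambda$. Since $\tau\le T\lambda^{-3}$, the terms containing $J$ and $K$ in \eqref{mild} are $\prec\lambda^{1/2}$ and $\prec\lambda$. The term $\lambda\cM_1$ is $o(1)$ by the bound \eqref{kol}, because the horizon tends to zero in the original time scale.

Put $\delta=\lambda^{3-j}$. As long as $\delta t\le\tau^\eps$, we obtain
\[
\tilde X^\eps_{\delta t}=P_{\delta t+\eps}X_0+\int_0^tP_{\delta(t-s)+\eps}\,e(\tilde X^\eps_{\delta s})\,ds+o(1).
\]
By uniform continuity, $\hat X_t$ satisfies the same relation. Gronwall's lemma gives $\tilde X^\eps_{\delta t}-\hat X_t=o(1)$ up to the stopping time. With probability tending to one, the level $R$ is therefore not reached, and the convergence holds on $[0,T]$.

Finally, if $e$ does not vanish on the range of $X_0$, then $\tilde X^\eps$ moves by an amount of order one in a time of order $\delta\to0$. This rules out tightness. \qed

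\end{document}
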